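\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Approximation of H\"older and Sobolev homeomorphisms by piecewise affine homeomorphisms in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
Let $n=3$ or $n\ge5$, and let $h$ be a homeomorphism from a polyhedral cell in $\R^n$ into $\R^n$. If $h$ and $h^{-1}$ are H\"older continuous of exponent $\alpha$, we show that both can be approximated in the H\"older norm of an exponent $\beta=\beta(n,\alpha)>0$ by a piecewise affine homeomorphism and its inverse. If $h$ and $h^{-1}$ belong to $W^{1,p}$, we obtain such approximation in $W^{1,q}$ for $1\le q\le p/C(n)$, with convergence of elastic energies that blow up as the Jacobian tends to zero. Both results come from a quantitative form of the classical approximation theorems: the bi-Lipschitz constant of the approximation is bounded by a fixed power of the local distortion of $h$.

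\section{Introduction}

A deformation in nonlinear elasticity must be one-to-one, and so must its finite element approximations. This led Ball \cite{Ball}, following Evans, to ask whether a Sobolev homeomorphism is a limit, in its own norm, of piecewise affine homeomorphisms. The physical energies also penalize compression, so one wants the inverses and the energies to converge as well; see the survey \cite{Hencl}.

Uniform approximation is classical. It holds for $n\le3$ \cite{Moise}. For $n\geq5$ it holds when the third cohomology group modulo $2$ of the domain vanishes, and not in general \cite{Connell,KS}. Bi-Lipschitz approximation is possible for all $n\ne4$ \cite{Sullivan,TV}, and fails for $n=4$ \cite{DS}. These theorems give no explicit bound on the derivatives.

Bellido and Mora-Corral \cite{BM} made the planar construction quantitative. They proved that a planar homeomorphism which is $C^\alpha$ together with its inverse is a limit of piecewise affine ones in $C^\beta$, for some $\beta(\alpha)>0$. The planar Sobolev problem was then solved in \cite{IKO,HP}, and planar inverses were treated in \cite{DP,Pratelli}. For $n=3$, the recent preprints \cite{OAI} give approximation in $W^{1,p}$ for all finite $p$; they do not assert convergence of the inverses or of singular energies, and they do not apply to H\"older maps. For $n\ge4$ there are counterexamples when $p<\lfloor n/2\rfloor$ \cite{HV,CHT}, and there is a positive result for bi-Lipschitz maps outside a set of small measure \cite{DRS}. We know of no earlier approximation theorem for general bi-H\"older homeomorphisms when $n\ge3$, or for general bi-Sobolev homeomorphisms when $n\ge5$.

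We prove both. In the two statements below, $n=3$ or $n\ge5$, and $\Omega\subset\R^n$ is a compact polyhedron that is the closure of a Lipschitz domain $\Omega^\circ$ and satisfies $H^3(\Omega;\Z_2)=0$. The last condition is automatic if $n=3$ or if $\Omega$ is contractible. Without it, both theorems hold with ``bi-Lipschitz'' in place of ``piecewise affine''.

\begin{theorem}\label{th:holder}
Let $0<\alpha\le1$. There is $\kappa\ge1$, depending only on $n$ and $\min\{\alpha,1/2\}$, with the following property. Let $h:\Omega\to\R^n$ be an embedding with $h\in C^\alpha(\Omega)$ and $h^{-1}\in C^\alpha(h(\Omega))$, and let
\[
0<\beta<\frac{\alpha}{\alpha+\kappa(1/\alpha-1)} .
\]
Then there are piecewise affine embeddings $f_j:\Omega\to h(\Omega)$ such that
\[
\|f_j-h\|_{C^\beta(\Omega)}+\|f_j^{-1}-h^{-1}\|_{C^\beta(f_j(\Omega))}\to0 .
\]
\end{theorem}

\begin{theorem}\label{th:sobolev}
There is $C(n)$ with the following property. Let $q\ge1$ and $p\ge C(n)q$. Let $h:\Omega^\circ\to\R^n$ be an embedding with $h\in W^{1,p}(\Omega^\circ)$ and $h^{-1}\in W^{1,p}(h(\Omega^\circ))$. Then there are piecewise affine embeddings $f_j:\Omega\to h(\Omega^\circ)$ such that
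\[
f_j\to h\ \text{ in }W^{1,q}(\Omega^\circ),\qquad f_j^{-1}\to h^{-1}\ \text{ in }W^{1,q}_{\rm loc}(h(\Omega^\circ)),
\]
and $\int_\Omega W(Df_j)\to\int_\Omega W(Dh)$ for every continuous function $W$ on the invertible matrices with $|W(A)|\le C(|A|^q+|A^{-1}|^q)$.
\end{theorem}

The energies $|A|^a+|\det A|^{-b}$ are included when $q\ge\max\{a,nb\}$. If $h$ and $h^{-1}$ lie in $W^{1,p}$ for all finite $p$, we obtain approximation for all finite $q$. In general both theorems lose in the exponent, so Theorem \ref{th:sobolev} does not settle the Ball--Evans problem with $q=p$ for $n\ge5$.

The topological framework is not new. We use engulfing, due to Stallings \cite{Stallings}, in the radial form of Connell \cite{Connell}, and the gluing method of Edwards and Kirby \cite{EK} and Sullivan \cite{Sullivan}. Our main contribution is to carry out radial engulfing with polynomial bounds. The usual proof moves one simplex at a time, and multiplying the Lipschitz constants of these moves gives an exponential bound. We use a bounded number of moves instead.

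Section \ref{se:notation} fixes the notation and Section \ref{se:plan} explains the strategy. Section \ref{se:gluing} glues local approximations. Sections \ref{se:high} and \ref{se:three} prove the engulfing theorem, and Section \ref{se:local} derives the local approximations from it. Section \ref{se:pl} passes to piecewise affine maps, and Section \ref{se:estimates} proves the two theorems.

\section{Notations and definitions}\label{se:notation}

An \emph{embedding} is a homeomorphism onto its image. It is \emph{locally $L$-bi-Lipschitz} if it is $L$-bi-Lipschitz near each point. We always take $L\ge2$, so that constants can be absorbed in powers of $L$. A homeomorphism is \emph{supported in} $A$ if it is the identity outside $A$. We use three elementary facts without comment.
\begin{itemize}
\item An embedding of $\bar B(x,r)$ that moves points by at most $d$ covers $B(x,r-d)$.
\item A locally $L$-bi-Lipschitz embedding $e$ of $B(x,r)$ covers $B(e(x),r/L)$.
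\item Points and hyperplanes are removable for local Lipschitz bounds on continuous maps.
\end{itemize}

Fix $\alpha\in(0,1]$ and let $N\ge2$. An embedding $E$ of a bounded metric space is \emph{$N$-H\"older} if
\[
N^{-1}d(x,y)^{1/\alpha}\le|E(x)-E(y)|\le N\,d(x,y)^\alpha .
\]
A quantity is \emph{polynomial} if it is at most $N^C$. A \emph{polynomially small} number is one of the form $N^{-C}$. Two sets are \emph{polynomially separated} if their distance is at least $N^{-C}$. These exponents $C$ may depend on $n$, $\alpha$, the accuracy parameters of the statement being proved, and exponents chosen earlier. They never depend on $E$ or $N$.

A homeomorphism is \emph{moderate} if it is $N^C$-bi-Lipschitz. A smooth map is moderate if each of its derivatives has a polynomial bound, and a diffeomorphism is moderate if both it and its inverse are. A composition of boundedly many moderate maps is moderate.

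Let $E$ be an $N$-H\"older embedding of an $n$-dimensional domain, and consider points polynomially separated from the boundary. There, any polynomially small accuracy in the coordinates $E^{-1}$ is guaranteed by a polynomially small Euclidean accuracy, and conversely. Also, mollification turns a map with polynomial H\"older constant into a moderate smooth map, with any prescribed polynomially small error.

When $E$ is defined on $S^{n-1}\times[0,1]$, we write $(\theta,s)=E^{-1}$ on the image of the open cylinder. Sets such as $\{s\le b\}$ are subsets of this image. \emph{Levels} are numbers in $(0,1)$ that are polynomially separated from each other and from $0$ and $1$.

\section{Plan of the proof}\label{se:plan}

\begin{description}
\item[\it Step 1: Gluing.] Suppose that $h$ has a bi-Lipschitz approximation on each cube of a grid of side $\e$, with error a small fixed multiple of $\e$. We join these into one embedding. The bi-Lipschitz constant is raised to a fixed power (Proposition \ref{prop:glue}).

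\item[\it Step 2: Engulfing.] In the coordinates of an $N$-H\"older cylinder, we push $\{s\le b\}$ into $\{s<a'\}$ by a moderate homeomorphism that hardly changes $\theta$ (Theorem \ref{th:engulf}). For $n\ge5$ we use general position, and for $n=3$ surfaces of least area.

\item[\it Step 3: Local approximations.] Step 2 carries an approximation of $h$ from one annulus to a concentric annulus of a very different size (Proposition \ref{prop:transport}). In the H\"older case we start at a fixed large scale. In the Sobolev case we start at a small scale where $h$ is nearly affine.

\item[\it Step 4: Piecewise affine maps.] A compactness argument replaces a bi-Lipschitz map by piecewise affine ones (Proposition \ref{prop:pl}). No explicit bound is needed here, because the bi-Lipschitz map is already fixed.

\item[\it Step 5: Estimates.] The polynomial bounds give H\"older convergence by interpolation, and Sobolev convergence by domination.
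\end{description}

\section{Extension and gluing}\label{se:gluing}

In this section $n\ge2$ and $C$ depends only on $n$. The first lemma is the Mazur--Morse argument in the form given by Gehring \cite{Gehring}; we keep track of the constant.

\begin{lemma}\label{le:schoenflies}
Let $e$ be a locally $L$-bi-Lipschitz embedding in $\R^n$ of a neighbourhood of $A=\{1\le|x|\le10\}$. Suppose that the image of the inner sphere lies in the bounded component of the complement of the image of the outer sphere. Then there is a locally $L^C$-bi-Lipschitz embedding of a neighbourhood of $\bar B(0,10)$ that agrees with $e$ near $\{|x|=10\}$.
\end{lemma}
\begin{proof}
Fix $p$ with $|p|=2$ and assume $e(p)=0$. We work in $S^n=\R^n\cup\{\infty\}$. Since $e(A)\subset B(0,CL)$, passing to the spherical metric costs a power of $L$. Let $D_1$ and $D_2\ni\infty$ be the two components of $S^n\setminus e(A)$.

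Put $r=L^{-10}$ and $\iota=\iota_2\circ\iota_1$, defined as follows. The map $\iota_1$ is radial about $0$, is supported in $B(0,3/2)$, and shrinks $B(0,1)$ to $B(0,L^{-20})$. The map $\iota_2$ is radial about $p$, with piecewise linear profile taking $0,r,3,7,13$ to $0,r,2r,1/4,1/2$. Then $F=e\iota e^{-1}$ maps $S^n\setminus(D_1\cup D_2)$ onto $S^n\setminus(E_1\cup E_2)$, where
\[
E_1=e\iota(B(0,1)),\qquad E_2=S^n\setminus e\iota(\bar B(0,10)),
\]
and $F$ is the identity on $B(0,r/L)$. The point $y_0=e\iota(0)$ satisfies $r/L\le|y_0|\le2Lr$. Moreover $E_1\subset B(y_0,L^{-19})$, and $E_2$ misses $B(0,1/(4L))$. Hence the sphere through $0$ with centre $y_0$ separates $E_1$ from $E_2$.

After an inversion about $0$ and a rotation, of spherical distortion at most $L^C$, we may therefore assume the following. The map $F$ is the identity outside the unit ball, which contains all four holes. Also $E_2\subset\{x_n<c\}$ and $E_1\subset\{x_n>c+L^{-C}\}$ for some $c$.

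Let $\tau(x)=x+(3,0,\dots,0)$. For $i=0,1$, let $H_i$ equal $\tau^jF\tau^{-j}$ on the $j$th translate of the unit ball for all $j\ge i$, and the identity elsewhere. Let $T$ be an $L^C$-bi-Lipschitz shear equal to the identity for $x_n\le c$ and to $\tau$ for $x_n\ge c+L^{-C}$. The map $G=H_1^{-1}TH_0$ equals
\begin{itemize}
\item $\tau$ near $\tau^j\partial D_1$, for $j\ge0$;
\item the identity near $\tau^j\partial D_2$, for $j\ge1$;
\item $F$ near $\partial D_2$.
\end{itemize}
Extend $G$ by $\tau$ and by the identity over the first two families of holes. It becomes a locally $L^C$-bi-Lipschitz homeomorphism from $\R^n\setminus D_2$ onto $\R^n\setminus E_2$ with bounded displacement. So it is also locally $L^C$-bi-Lipschitz in the spherical metric, including at $\infty$. In the original coordinates, $G^{-1}e\iota$ is the required embedding.
\end{proof}

The next lemma is a local version of Sullivan's deformation theorem \cite{Sullivan,TV}. Power bounds for that theorem are known; see \cite{Alattar}. We include a proof in which dyadic layers take the place of Sullivan's hyperbolic manifold.

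\begin{lemma}\label{le:cut}
Let $U\subset\R^n$ be open, and let $e:U\to\R^n$ be an embedding with $|e-\id|\le d$ that is bi-Lipschitz near each point. There is an embedding $\hat e$ of $\{x:\bar B(x,Cd)\subset U\}$ with
\[
|\hat e-\id|\le Cd,\qquad \hat e=\id\ \text{ for }x_n\le0,\qquad \hat e=e\ \text{ for }x_n\ge Cd .
\]
If $e$ is locally $L$-bi-Lipschitz on $B(x,Cd)$, then $\hat e$ is $L^C$-bi-Lipschitz near $x$. If $e=\id$ on $B(x,Cd)$, then $\hat e=\id$ near $x$.
\end{lemma}
\begin{proof}
Let $\mathbb T=\R^{n-1}/\Z^{n-1}$. We use the relative $h$-principle for immersions of open manifolds \cite{EM}. It says that an equidimensional immersion given near the boundary of $\mathbb T\times[a,b]$, which extends to a map covered by a tangent bundle isomorphism, extends to an immersion of the complement of an interior point, in the same homotopy class.

By the absolute version of this principle, there is an immersion $\gamma$ into $\R^n$ of a neighbourhood of $\mathbb T\times\{1\}$ with $D\gamma$ null-homotopic in $GL_n^+$. Put $\gamma(x)=\gamma(2x)$ near $\mathbb T\times\{1/2\}$. Extend $\gamma$ over $\mathbb T\times[1/2,1]$ minus a small ball. Then lift it, and extend it to the lower dyadic layers by $\gamma(x)=\gamma(2x)$. The result is bounded, and $|(D\gamma)^{-1}|\le Cx_n$. So $x+\gamma(x)$ is an immersion below some dyadic height, with derivative homotopic to $D\gamma$. Apply the $h$-principle once more, with target $\mathbb T\times\R$, to join this immersion to the identity at height $1$.

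We obtain an immersion $\sigma$ of $\{x_n>0\}$ minus a family of balls $P_i$, with $\sigma-\id$ bounded and $\sigma=\id$ for $x_n\ge1$. The balls $4P_i$ are disjoint and lie in $\{0<x_n<1\}$, and their radii are comparable to their heights. Put $m(x)=\min\{x_n,1\}$. By compactness and self-similarity, there is $c>0$ such that, for $x\notin\bigcup\frac32P_i$, the restriction of $\sigma$ to $B(x,cm(x))$ is uniformly bi-Lipschitz after a dilation of ratio $1/m(x)$.

By scaling we may assume that $d$ is a small constant. For $x$ as above, define $\tilde e(x)\in B(x,cm(x))$ by $\sigma\tilde e(x)=e\sigma(x)$. Then $|\tilde e(x)-x|\le C_1dm(x)$, with $C_1$ independent of $d$. Two points with the same image under $\tilde e$ lie in a ball on which $\sigma$ is injective, so $\tilde e$ is injective. Its local bi-Lipschitz constant is at most a constant times that of $e$.

Apply Lemma \ref{le:schoenflies} to the shell between $2P_i$ and $3P_i$, and so redefine $\tilde e$ on $3P_i$. If $\tilde e$ is the identity on this shell, use the identity. The new image of $3P_i$ is the region enclosed by $\tilde e(\partial(3P_i))$. A nearby point outside $3P_i$ can be joined radially to $\partial(4P_i)$, so its image lies outside this region. Thus injectivity is preserved.

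The resulting map preserves the upper half-space and moves $x$ by at most $Cm(x)$. Extend it by the identity for $x_n\le0$. Its values near $x$ depend only on the values of $e$ within bounded distance of $x$, and all the assertions follow.
\end{proof}

For $z\in\e\Z^n$, put $Q_z=z+(-\e,\e)^n$.

\begin{proposition}\label{prop:glue}
There is $\delta_1=\delta_1(n)>0$ with the following property. Let $h:U\to\R^n$ be an embedding, and let $V$ be an open set whose $2C\e$-neighbourhood lies in $U$. For each $z$ within $C\e$ of $V$, let $g_z:Q_z\to h(U)$ be a locally bi-Lipschitz embedding with $|h^{-1}g_z-\id|\le\delta_1\e$. Then there is an embedding $f:V\to h(U)$ with $|h^{-1}f-\id|\le\e$ such that, for $x\in V$:
\begin{enumerate}
\item[(a)] if all $g_z$ with $|z-x|\le C\e$ are locally $L$-bi-Lipschitz, then $f$ is $L^C$-bi-Lipschitz near $x$;
\item[(b)] if they are all restrictions of one map $g$, then $f=g$ near $x$.
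\end{enumerate}
\end{proposition}
\begin{proof}
We glue in one coordinate direction at a time. Before step $i$ we have one embedding $G$ for each value of $(z_i,\dots,z_n)$, with $|h^{-1}G-\id|\le d_i:=C^i\delta_1\e$. It is defined on the part of a neighbourhood of $V$ where $|x_j-z_j|<\e-d_i$ for $j\ge i$.

Let $G'$ and $G$ correspond to $z_i$ and $z_i+\e$, the other indices being equal. On the overlap of their domains, shrunk by $2d_i$, the map $e=G'^{-1}G$ is defined and satisfies $|e-\id|\le2d_i$. Apply Lemma \ref{le:cut} across the hyperplane $x_i=z_i+\e/2$. Then $G'\hat e$ equals $G'$ on one side of a thin slab and $G$ on the other.

For small $\delta_1$ these slabs are far apart. So each row of maps is joined into one map, with error at most $d_{i+1}$. Two points with the same image are at most $2d_{i+1}$ apart. They therefore lie in a set on which the map is a single $G$ or $G'\hat e$, and so they coincide. After $n$ steps we obtain $f$. Properties (a) and (b) follow from the last two assertions of Lemma \ref{le:cut}.
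\end{proof}

\section{Engulfing in dimension at least five}\label{se:high}

\begin{theorem}\label{th:engulf}
Let $n=3$ or $n\ge5$, and fix $\eta>0$. Let $E:S^{n-1}\times[0,1]\to\R^n$ be $N$-H\"older, and let $a<a'<b<b'$ be levels. There is a moderate homeomorphism $\psi$ of $\R^n$, supported in $\{a<s<b'\}$, such that
\[
|\theta\circ\psi-\theta|\le\eta,\qquad \psi(\{s\le b\})\subset\{s<a'\}.
\]
\end{theorem}

In this section $n\ge5$. We translate the image of $E$ into $B(0,N^C)$. A \emph{move} is a moderate diffeomorphism, supported in $\{a<s<b'\}$, that changes $\theta$ by at most $\eta$. We only compose boundedly many moves, so we may use a smaller $\eta$ for the factors without comment.

Consider a translate of the cubical grid of mesh $\ell$. Let $\Gamma^*_j$ be the $j$-skeleton of its dual grid, that is, the set of points with at least $n-j$ coordinates midway between grid values.

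\begin{proposition}\label{prop:skeleton}
Let $-1\le k\le n-3$.
\begin{enumerate}
\item[(A)] For every sufficiently small polynomially small $\ell$, every translate of the grid and every polynomially small $\rho$, some move takes $\{y:\ s(y)\le b,\ \dist(y,\Gamma^*_{n-k-1})\ge\rho\}$ into $\{s<a'\}$.
\item[(B)] There is $C_0$ with the following property. If $Z\subset\{s\le b\}$ is covered by polynomially many balls whose radii satisfy $\sum r_i^{k+1}\le N^{-C_0}$, then some move takes $Z$ into $\{s<a'\}$.
\end{enumerate}
The exponent $C_0$ does not depend on the number of balls, although the bounds for the move do.
\end{proposition}

\begin{proof}
For $k=-1$ the sets are empty. For $k\ge0$, (A) implies (B). Indeed, fix $\ell$. The $\rho$-neighbourhood of a random translate of $\Gamma^*_{n-k-1}$ meets the $i$th ball with probability at most $C((r_i+\rho)/\ell)^{k+1}$. These numbers sum to less than $1$ if $C_0$ is large and $\rho$ is polynomially small.

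It remains to prove (A) for $k\ge0$, assuming (B) for $k-1$ and all choices of levels. Take equally spaced levels
\[
a=a_0<a_1<\dots<a_9=a',\qquad b=b_0<b_1<\dots<b_4=b' .
\]
The mesh and all errors below are so small that they change $s$ by much less than the gaps between levels, and $\theta$ by much less than $\eta$.

\medskip\noindent\emph{Reduction to a skeleton.}
Let $P$ be the union of the $k$-faces of the grid contained in $\{a_1\le s\le b_1\}$. It suffices to find a move supported in $\{s>a_2\}$ that takes $P$ into $\{s<a_8\}$. Such a move takes the $\rho'$-neighbourhood of $P$ into $\{s<a'\}$, for some polynomially small $\rho'$.

To see that this suffices, use coordinates in which the grid is $\ell\Z^n$. Take the vector field with components $-\ell\sin(2\pi y_i/\ell)$, and multiply it by a moderate cut-off that equals $1$ on $\{a_1\le s\le b_1\}$ and is supported in $\{a<s<b'\}$. For small $\ell$ its Lipschitz constant is bounded. So its flow for a time $C\log N$ is a move, and each trajectory stays in one cube. A point of the set in (A) has at least $n-k$ coordinates that are not within $\rho/\sqrt n$ of a midpoint. The flow drives these coordinates towards grid values. Hence it takes the set into the union of $\{s\le a_2\}$ and the $\rho'$-neighbourhood of $P$.

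\medskip\noindent\emph{The tracks.}
By (B) for $k-1$, a move $\psi_0$ supported in $\{a_2<s<b_2\}$ takes the $(k-1)$-skeleton of $P$ into $\{s<a_3\}$. Put
\[
M=\{x\in P:s(\psi_0x)\ge a_4\},\qquad M_0=\{x\in M:s(\psi_0x)\le a_5\}.
\]
The parts of $M$ in different faces are polynomially separated from each other and from the boundaries of the faces.

Let $J=[-1,2]$, and let $\bar t$ be the point of $[0,1]$ nearest to $t$. Let $\Phi$ be a fine mollification of
\[
(y,t)\mapsto E\bigl(\theta(y),(1-\bar t)s(y)+\bar t a_6\bigr).
\]
Put $F_0(x,t)=y+\Phi(y,t)-\Phi(y,0)$, where $y=\psi_0x$. Using a cut-off away from $M\times J$, we regard $F_0$ as a moderate smooth map on $\R^{n+1}$.

We perturb $F_0$ at random, as in the projection arguments of \cite{HK}. Put $F=F_0+\sum_j\xi_j\phi_j$, where the $\phi_j$ are the functions $x_1,\dots,x_n,|x|^2,t$. The $\xi_j\in\R^n$ are independent and uniformly distributed in a ball of polynomially small radius.

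We call $F(\{x\}\times J)$ the \emph{track} over $x$. All tracks lie in $\{s<b_3\}$, and $\theta$ is almost constant on each. The points $F(x,1)$, and the tracks over points close to $M_0$, lie in $\{s<a_7\}$.

The map $y\mapsto y+\sum\xi_j\phi_j(\psi_0^{-1}y,0)$, suitably cut off, is a move $C^1$-close to the identity. It takes $\psi_0x$ to $F(x,0)$ for $x\in M$. After this move, the image of $P\setminus M$ lies below $(a_4+a_5)/2$, and the tracks over $M\setminus M_0$ lie well above that level.

\medskip\noindent\emph{Counting crossings.}
Let $\delta$ be polynomially small, and put $\delta'=\delta^2$ and $\tau=\delta^{1/(3n+1)}$. In this part of the proof the exponents $C$ do not depend on $\delta$. A \emph{$\delta$-crossing at $x$} is a pair of distinct points $p=(x,t)$ and $q=(y,u)$ of $M\times J$ with
\[
|F(p)-F(q)|\le\delta|p-q| .
\]
It is \emph{early} if $t<u$ and \emph{late} if $t>u$. Reversing an early crossing gives a late one.

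Parametrize pairs over the same face by $q=p+r\omega$, with $|\omega|=1$. The quotient $(F(p)-F(q))/|p-q|$ has a polynomial Lipschitz constant in $(p,r,\omega)$. For pairs over different faces it has one in $(p,q)$. So the pairs are covered by $N^C\delta^{-2k-2}$ cells, on each of which $p$ and $q$ vary by at most $\delta$ and the quotient by at most $N^C\delta$. Because of the linear terms in the perturbation, a given cell contains a $\delta$-crossing with probability at most $N^C\delta^n$. The expected number of such cells is therefore at most
\begin{equation}\label{eq:count}
N^C\delta^{n-2k-2}\le N^C\delta^{1-k}.
\end{equation}

Let $B$ be the set of $x\in M$ for which one of the following holds.
\begin{enumerate}
\item[(i)] There is a $\delta$-crossing at $x$ for which one of $|t-u|$, $|x-y|$, $|u|$, $|u-1|$ is at most $\tau$.
\item[(ii)] There are $\delta$-crossings $((x,t),(y,u))$ and $((x',t'),(y',u'))$ with $|x-x'|\le4\delta$, such that $u-t$, $t'-u'$, $|x-y|$ and $|x'-y'|$ all exceed $\tau$.
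\end{enumerate}
If $k\ge1$, at most $N^C\tau^{1/2}\delta^{-2k-2}$ cells are relevant to (i). If $k=0$, the left side of \eqref{eq:count} is at most $N^C\delta^3$. In both cases the expected number of cells contributing to (i) is at most $N^C\tau^{1/2}\delta^{1-k}$.

In (ii) we may replace $x'$ by $x$, at the cost of an error $N^C\delta$. There are then $3k+4$ parameters. Evaluate the two differences on the functions $|\cdot-x|^2$ and $t$, which are combinations of the $\phi_j$ modulo constants. The resulting determinant has absolute value
\[
|y-x|^2(t'-u')+|y'-x|^2(u-t)\ge\tau^3 .
\]
So both differences of $F$ are at most $N^C\delta$ with probability at most $N^C(\delta^2/\tau^3)^n$. Since $n\ge k+3$, the expected number of cells contributing to (ii) is at most
\[
N^C\tau^{-3n}\delta^{2n-3k-4}\le N^C\tau\,\delta^{1-k}.
\]

By Markov's inequality we can fix the $\xi_j$ so that two things hold. First, $B$ is covered by $N^C\tau^{1/2}\delta^{1-k}$ balls of radius $\delta$. Second, the $\delta'$-crossings lie in at most $N^C(\delta')^{1-k}$ cells of size $\delta'$.

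Let $\mathcal L$ be the set of points with a late $\delta$-crossing, and let $D(x)=\dist(x,M_0\cup B\cup\mathcal L)$. There are about $1/\delta$ shells
\[
S=\{r\le D\le r+\delta'\},\qquad r\in[\delta,2\delta]\cap\delta'\Z ,
\]
and each cell of size $\delta'$ meets boundedly many of them. So we can choose $S$ such that the set $B'$ of points having a $\delta'$-crossing with $y\in S$ is covered by $N^C\delta(\delta')^{1-k}$ balls of radius $\delta'$.

Let $Z$ be the union of the tracks over the $5\delta$-neighbourhood of $B$ and the $2\delta'$-neighbourhood of $B'$. It is covered by polynomially many balls with $\sum r_i^k\le N^C\tau^{1/2}$. We now fix $\delta$ so small that (B) for $k-1$ applies to $Z$, with the levels $a_7<a_8<b_3<b_4$. From here on, exponents may depend on this choice.

\medskip\noindent\emph{Sliding.}
Let $A\subset M\setminus M_0$ be compact, and let $A^+$ be its $\delta'/2$-neighbourhood in $M$. Let $\chi,\chi':M\to[0,1]$ be moderate smooth functions that agree outside $A$. Suppose that
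\begin{itemize}
\item no $\delta$-crossing has both its points over $A^+$;
\item the tracks over $A$ are polynomially separated from $\{F(y,\chi(y)):y\notin A^+\}$.
\end{itemize}
We claim that a move supported near these tracks takes $F(x,\chi(x))$ to $F(x,\chi'(x))$ for all $x\in M$.

By the first condition, $F$ embeds $A^+\times J$. Away from the boundary, the image has a normal tube of polynomially small radius $\rho''$, which we may take as small as we wish. Let $\mathcal P(x,t)$ be the projection onto the normal space, and solve
\[
\partial_t\Pi=[\partial_t\mathcal P,\mathcal P]\,\Pi,\qquad\Pi(x,0)=I .
\]
The solution is orthogonal and transports the normal spaces. By variation of constants, its derivatives have polynomial bounds. Hence $(x,t,v)\mapsto F(x,t)+\Pi(x,t)v$, with $v$ normal at $(x,0)$, gives moderate coordinates on the tube.

In these coordinates take the time-one flow of
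\[
(\chi'-\chi)(x)\,\zeta_1(t)\,\zeta_2(|v|/\rho'')\,\partial_t .
\]
Here $\zeta_1$ and $\zeta_2$ are fixed cut-offs, equal to $1$ on $[0,1]$ and near $0$ respectively. The flow changes only $t$, so it is moderate and keeps each point near one track. By the second condition it does not disturb the rest of the surface. This proves the claim.

\medskip\noindent\emph{Two slides suffice.}
Choose $\chi_1$ equal to $0$ on $\{D\le r\}$ and to $1$ on $\{D\ge r+\delta'\}$, and take $A=\{D\ge r\}$. Then $A^+$ misses $B\cup\mathcal L$. A crossing with both points over $A^+$ would either be late at one of them or satisfy (i), so there is none. By (i), the tracks over $A$ have no $\delta$-crossing with points $(y,0)$. So we can slide from $0$ to $\chi_1$.

Next let $\zeta:M\to[0,1]$ be a moderate function that vanishes within $4\delta$ of $M_0\cup B$ and within $\delta'$ of $B'$. Let it equal $1$ outside the corresponding $5\delta$- and $2\delta'$-neighbourhoods. Put $\chi_2=\chi_1+(1-\chi_1)\zeta$, and let $A$ now be the support of $\chi_2-\chi_1$.

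A point $x\in A^+$ has $D(x)<3\delta<\dist(x,M_0\cup B)$. So it lies within $3\delta$ of a point of $\mathcal L\setminus B$. Since $x\notin B$, conditions (i) and (ii) show that $x$ has no early crossing. Thus again no $\delta$-crossing has both its points over $A^+$.

Now let $x\in A$ and $y\notin A^+$. If $\chi_1(y)\in\{0,1\}$, then $(y,\chi_1(y))$ is not part of a $\delta$-crossing at $x$, by (i). Otherwise $y\in S$, and it is not part of a $\delta'$-crossing at $x$, because $x\notin B'$. As $|x-y|\ge\delta'/2$, the required separation holds. So we can slide from $\chi_1$ to $\chi_2$.

Since $\chi_2=1$ wherever $\zeta=1$, the image of $P$ now lies in $\{s<a_7\}\cup Z$. A last move, given by (B) for $k-1$, takes it into $\{s<a_8\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:engulf} for $n\ge5$]
Keep the levels $a_i$, $b_i$. Fix a grid for which (A) holds with $k=n-3$ and the levels $a_2<a'<b_1<b'$. For polynomially small $\rho$, let $Z$ be the part of the $\rho$-neighbourhood of $\Gamma^*_2$ in $\{a_2\le s\le b_1\}$. It is covered by $N^C\rho^{-2}$ balls of radius $\rho$.

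Since $2\le n-3$, we may apply (B) with $k=2$ and with $s$ reversed. This gives a move $\psi_+$, supported in $\{a_1<s<b_1\}$, with $\psi_+(Z)\subset\{s>b\}$. The set $\psi_+^{-1}(\{s\le b\})$ lies in $\{s<b_1\}$ and misses $Z$. By (A), a move $\psi_-$ supported in $\{s>a_2\}$ takes it into $\{s<a'\}$. Put $\psi=\psi_-\psi_+^{-1}$.
\end{proof}

\section{Engulfing in dimension three}\label{se:three}

Let $\mathbb D(r)$ be the closed planar disc of radius $r$ about $0$. Let $E$ be an $N$-H\"older embedding of the model $\mathbb D(4)\times[0,5]$ in $\R^3$. We identify subsets of the model with their images. Heights and linking numbers refer to the model, and metric bounds refer to the target. A \emph{moderate surface} is a smooth closed embedded surface whose diameter is polynomial and whose normal injectivity radius is at least $N^{-C}$.

\begin{lemma}\label{le:surface}
Let $Y\cong\Sigma\times[0,1]$ be a fixed smooth product region in the interior of the model, where $\Sigma$ is a sphere or a torus. Then $Y$ contains a moderate surface diffeomorphic to $\Sigma$ that generates $H_2(Y)$ and is polynomially separated from $\partial Y$.
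\end{lemma}
\begin{proof}
Mollifying $E$ on $\Sigma\times\{1/2\}$ gives a singular surface $u$ of polynomial area. By Moise's theorem \cite{Moise}, $E$ is a uniform limit of smooth embeddings on $Y$. So there is a smooth manifold $Y_0\cong\Sigma\times[0,1]$ inside $E(\Sigma\times[1/4,3/4])$ such that $u:\Sigma\to Y_0$ and the inclusion $Y_0\subset Y$ are homotopy equivalences. No bounds on $Y_0$ are needed. Give $Y_0$ a metric with strictly convex boundary that dominates the Euclidean metric and equals it near $u(\Sigma)$.

We use two theorems on compact $3$-manifolds with convex boundary. A sphere of least area among homotopically nontrivial spheres exists, and is embedded or doubly covers a projective plane \cite{MY}. In an irreducible orientable manifold, an incompressible torus homotopic to a two-sided embedding has a least area representative, which is embedded or doubly covers a one-sided surface \cite{FHS}. There are no closed one-sided surfaces in $\R^3$. So we obtain an embedded copy of $\Sigma$ that generates $H_2(Y)$ and has polynomial area.

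Take a standard periodic triangulation of $\R^3$ of polynomially small mesh. By Crofton's formula, a suitable translate has polynomially many edge intersections with the surface. Apply Kneser's normalization procedure \cite[\S3.3]{Matveev}. It increases neither this number, nor the total genus, nor the set of tetrahedra met, and it preserves the homology class in $Y$. Some component of the resulting normal surface is homologically nontrivial in $Y$, and hence separates the two ends. Its genus is that of $\Sigma$, since spheres in $T^2\times[0,1]$ are null-homologous.

This component has polynomially many normal discs, and there are only finitely many local configurations of disc types. Laying the sheets along fixed smooth models for these configurations, at polynomially small spacing, gives a moderate surface.
\end{proof}

\begin{lemma}\label{le:box}
There is a moderate homeomorphism of $\R^3$, supported in the interior of the model, that takes $K=\mathbb D(1)\times[0,3]$ below height $2$.
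\end{lemma}
\begin{proof}
The circle $c=\partial\mathbb D(2)\times\{1\}$ bounds the two discs
\[
\Delta_0=\mathbb D(2)\times\{1\},\qquad\Delta_1=(\partial\mathbb D(2)\times[1,4])\cup(\mathbb D(2)\times\{4\}).
\]
In the model, let $V'\subset V$ be the tubes of radii $1/4$ and $1/2$ about $c$, and let $W_i$ be the $1/10$-neighbourhood of $\Delta_i$. Then $W_0\cap W_1$ lies well inside $V'$, and $W_i\setminus V'$ is simply connected. Lemma \ref{le:surface} gives moderate spheres $\Sigma_i\subset W_i$ enclosing $\Delta_i$, and a moderate torus $T\subset V\setminus V'$. The map $H_1(T)\to H_1(V\setminus V')$ is an isomorphism, because $T$ generates $H_2(V\setminus V')$.

Move $T$ by a random, polynomially small rigid motion. A given pair of points comes within $\delta$ of a tangency with probability at most $N^C\delta^5$, and the pairs form $N^C\delta^{-4}$ cells. So we may assume that $T$ meets both spheres at angles at least $N^{-C}$. The intersection consists of polynomially many, polynomially separated circles. In a collar of $T$ of polynomially small width, the spheres are products over these circles.

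Each $\Sigma_i\cap T$ contains a circle that is essential in $T$. Otherwise a connected subsurface of $T$ carrying $H_1(T)$ would lie on one side of $\Sigma_i$. If it lay outside, it would miss $\Delta_i$. If it lay inside, it would lie in $W_i\setminus V'$. In either case all its loops would have linking number zero with $c$, which is false.

Now remove the inessential circles by surgery on both spheres, innermost in $T$ first. Each surgery uses two parallel copies of the disc that the circle bounds in $T$, and later surgeries use copies closer to $T$. Polynomially small spacing suffices. From $\Sigma_i$ we obtain a union of spheres that lies in $W_i\cup V$, misses $c$, and meets $T$ only in essential circles. Outside $V'$, the two unions remain polynomially separated.

Let $D_i$ be a disc cut off by an innermost essential circle on the $i$th union. Since $D_i$ misses $c$, its boundary is a longitude of $V\setminus V'$. This curve is homologically nontrivial in $V$, so $D_i$ lies outside $T$. Hence $D_0$ and $D_1$ are disjoint. Join them by an annulus in $T$ and round the corners. We obtain a moderate sphere $\Sigma$ such that
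\[
D_0\subset W_0\cup V,\qquad\Sigma\setminus D_0\subset W_1\cup V .
\]
In particular, $D_0$ lies at height at most $3/2$, and $\Sigma\setminus D_0$ is polynomially separated from $K$.

The sphere $\Sigma$ encloses $\mathbb D(1)\times[2,3]$. Indeed, take the vertical segment of the model through a point of this set. Its upper part meets $\Sigma$ only in $D_1$, and its lower part misses $D_1$. So the intersection number of the upper part with $\Sigma$ is the winding number of $\partial D_1$ about the segment, which is $\pm1$. The region enclosed by $\Sigma$ lies in $\mathbb D(3)\times[1/4,9/2]$, because this set contains $\Sigma$ and has connected complement.

We parametrize this region. Triangulate $\Sigma$ by polynomially many small, uniformly nondegenerate triangles. A plane triangulation with $m$ vertices has a straight-line drawing on the $m\times m$ grid, with any prescribed outer face \cite{Schnyder}. So each of the two discs bounded by $\partial D_0$ in $\Sigma$ has a neighbourhood with a locally moderate embedding in the plane. Apply Lemma \ref{le:schoenflies} in dimension $2$ to a normal collar of $\partial D_0$, once for each disc. This gives a moderate parametrization of $\Sigma$ by $S^2$ that takes the lower hemisphere to $D_0$.

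Now apply Lemma \ref{le:schoenflies} in dimension $3$ to a normal collar of $\Sigma$. We obtain a locally moderate embedding of a neighbourhood of the double cone $\{|x'|+|x_3|\le1\}$. It takes the boundary of the cone to $\Sigma$, and the lower half of that boundary to $D_0$.

Let $\rho$ be polynomially small. On each vertical line with $H=1-|x'|>\rho$, map $[-H,H]$ linearly onto $[-H,-H+2\rho]$, and $[H,H+\rho]$ linearly onto $[-H+2\rho,H+\rho]$. Use the identity elsewhere. Transferred to the target, this is a moderate homeomorphism. It takes the region enclosed by $\Sigma$ close to $D_0$. It fixes the points of $K$ outside that region, and these are already below height $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:engulf} for $n=3$]
Cover $S^2$ by the interiors of small discs, arranged in $m$ families, where $m$ is an absolute constant. We require that the fourfold enlargements have diameter at most $\eta/m$ and are disjoint within each family. Let $\rho_1,\dots,\rho_m$ be a Lipschitz partition of unity subordinate to the families. For polynomially small $\mu$, define functions on $S^2$ by
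\[
g_i=b-\bigl(b-\tfrac{a+a'}2\bigr)(\rho_1+\dots+\rho_i)+i\mu .
\]
Then $g_0=b$ and $g_m<a'$.

Over each enlarged disc of the $i$th family, use model coordinates in which the heights $0,2,3,5$ correspond to
\[
s=g_i-\mu,\qquad g_i,\qquad b+(m+1)\mu,\qquad b' ,
\]
interpolating linearly. These models are $N^C$-H\"older. The set $\{s\le g_{i-1}\}$ is contained in the union of $\{s\le g_i-\mu\}$ and the corresponding sets $K$. So Lemma \ref{le:box}, applied in all these disjoint models at once, takes $\{s\le g_{i-1}\}$ into $\{s\le g_i\}$. It changes $\theta$ by at most $\eta/m$. Compose the $m$ resulting maps.
\end{proof}

\section{Construction of the local approximations}\label{se:local}

From now on $n=3$ or $n\ge5$. Fix a centre $x_0$, and put $A(\rho)=\{\rho<|x-x_0|<e^3\rho\}$. A \emph{$(\delta,L)$-chart} for $h$ at scale $\rho$ is a locally $L$-bi-Lipschitz embedding $g$ of $A(\rho)$ with $|h^{-1}g-\id|\le\delta\rho$. We also put
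\[
h_\rho(y)=\rho^{-1}\bigl(h(x_0+\rho y)-h(x_0)\bigr).
\]
The next proof follows Connell's method of positioning spheres one at a time. The point is that the number of spheres does not depend on the scales.

\begin{proposition}\label{prop:transport}
For each $\delta>0$ there are $\delta_0=\delta_0(\delta)>0$ and $C=C(n,\alpha,\delta)$ with the following property. Suppose that $4\le\log(\rho_2/\rho_1)\le N$, and that $h_\rho$ is $N$-H\"older on $B(0,e^5)$ for all $\rho\in[\rho_1,\rho_2]$. If $h$ has a $(\delta_0,N)$-chart at one of the scales $\rho_1,\rho_2$, then it has a $(\delta,N^C)$-chart at the other.
\end{proposition}
\begin{proof}
Put $m=5+\log(\rho_2/\rho_1)$, and write $x=x_0+\rho_1e^{s-1}\theta$ with $s\in[0,m]$. The two annuli become $1<s<4$ and $m-4<s<m-1$. In this range, $|h(x)-h(x_0)|/|x-x_0|$ lies between $N^{-C}$ and $N^C$. In the target, use the change of variables
\[
h(x_0)+r\omega\ \mapsto\ \bigl(C'N+\log(r/\rho_1)\bigr)\,\omega,\qquad|\omega|=1,
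\]
with $C'$ so large that the new radius is at least $1$. On the relevant range, this map is $N^C$-bi-Lipschitz from the metric $|dy|/|y-h(x_0)|$ to the Euclidean metric.

In the new variables, $h$ becomes an $N^C$-H\"older embedding $E$ of $S^{n-1}\times[0,m]$. For nearby points this is the hypothesis at their common scale. For distant points the upper bound is trivial, and the lower bound is the hypothesis at the larger of the two radii. Under these changes of variables, the errors of charts change by bounded factors, and their bi-Lipschitz constants by polynomial factors. Since $m\le N+5$, Theorem \ref{th:engulf} applies to $E$ after rescaling $s$.

By symmetry, suppose that the given chart $g_0$ is defined on $1<s<4$. Choose an integer $J$ such that $\Delta=3/J$ is much smaller than $\delta$, and let $\delta_0$ be much smaller than $\Delta$. Put $u_j=1+j\Delta$ and $t_j=m-4+j\Delta$, for $0\le j\le J$. Inverting the maps of Theorem \ref{th:engulf}, we get moderate homeomorphisms $\varphi_j$, supported in $\{u_j-\Delta/2<s<t_j+\Delta/2\}$, with
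\[
\varphi_j(\{s\ge u_j-\Delta/4\})\subset\{s>t_j\},\qquad|\theta\circ\varphi_j-\theta|\le\Delta/(J+1).
\]
Define
\[
g(\theta,s)=\varphi_0\varphi_1\cdots\varphi_J\,g_0(\theta,s-m+5).
\]

Let $s\in[t_j,t_{j+1}]$. The point $g_0(\theta,s-m+5)$ has height between $u_j-\Delta/4$ and $u_{j+1}+\Delta/4$. It is fixed by $\varphi_i$ for $i\ge j+2$. After $\varphi_{j+1}$ and $\varphi_j$, its height lies between $t_j$ and $t_{j+1}+\Delta/2$. The remaining maps fix it. So the error of $g$ is at most $2\Delta$ in each of $s$ and $\theta$. Finally, $g$ is locally $N^C$-bi-Lipschitz, because $J$ depends only on $\delta$.
\end{proof}

We apply this with $\delta=\delta_1/\sqrt n$. If
\begin{equation}\label{eq:centre}
3\sqrt n\,\e\le|x_0-z|\le5\sqrt n\,\e,
\end{equation}
then $Q_z\subset A(\sqrt n\,\e)$. So a $(\delta,L)$-chart at scale $\sqrt n\,\e$ restricts to a map $g_z$ as required in Proposition \ref{prop:glue}.

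\section{From bi-Lipschitz to piecewise affine maps}\label{se:pl}

This section uses the finiteness method of V\"ais\"al\"a \cite{Vaisala}, who treated $n\le3$. Give a neighbourhood of a cubical complex its standard handle decomposition, with one $i$-handle for each $i$-cell. We need the following form of the relative approximation theorem. For $n=3$ see \cite{Moise,Hamilton}. For $n\ge5$ it is the obstruction theory of \cite[Essays I and IV]{KS}, where $\mathrm{Top}/\mathrm{PL}=K(\Z_2,3)$. Uniformity over compact families follows from \cite{EK}.

\begin{theorem}\label{th:KS}
Let $\mathcal K$ be a compact family of embeddings of a neighbourhood of an $i$-handle, and let $\delta>0$. There is $\delta'>0$ with the following property. Let $G$ be a piecewise affine embedding of a fixed neighbourhood of the attaching region that is $\delta'$-close to some $k\in\mathcal K$. After restriction to a fixed smaller neighbourhood, $G$ extends to a piecewise affine embedding near the handle that is $\delta$-close to $k$. The only exception is $n\ge5$ and $i=3$, where the extension exists provided that an obstruction in $\Z_2$ vanishes.

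For $n\ge5$ and $i=2$, two sufficiently close extensions of $G$ have a difference in $\Z_2$, which depends only on these two maps. Both values occur among the $\delta$-close extensions. Given an approximation over the handles of index at most $2$, the obstructions form a $3$-cocycle. Changing the extensions over the $2$-handles adds the coboundary of the cochain of differences.
\end{theorem}

\begin{proposition}\label{prop:pl}
Let $h$ be a locally $L$-bi-Lipschitz embedding of a neighbourhood of $\Omega$. There are piecewise affine embeddings $f_j$ of a fixed smaller neighbourhood, locally $L'(n,L)$-bi-Lipschitz, such that $f_j\to h$ uniformly and $Df_j\to Dh$ in measure on $\Omega$.
\end{proposition}
\begin{proof}
Fix $\omega>0$, and consider the cubes $Q\subset\Omega^\circ$ of a grid of side $\ell$. Call $Q$ good if there is an $L$-bi-Lipschitz affine map $A_Q$ such that $|h^{-1}A_Q-\id|\le\delta_1\omega\ell$ on $Q$, and $|Dh-DA_Q|\le\omega$ outside a fraction $\omega$ of $Q$. By the theorems of Rademacher and Lebesgue, the good cubes cover all of $\Omega$ except a set of measure $\omega$, once $\ell$ is small.

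Apply Proposition \ref{prop:glue} with $\e=\omega\ell$. Take $g_z=A_Q$ if $Q_z$ lies in a good cube $Q$, and $g_z=h$ otherwise. We get a locally $L^C$-bi-Lipschitz embedding $h'$, close to $h$, that equals $A_Q$ on the concentric cube of side $(1-C\omega)\ell$. It suffices to approximate $h'$ uniformly by locally $L'(n,L)$-bi-Lipschitz piecewise affine embeddings that equal $h'$ on most of each of these smaller cubes.

Take a much finer grid, and rescale the domain and the target so that its mesh is $1$. Let $A_0$ be a subcomplex consisting of disjoint cubes, one slightly inside each of the smaller cubes. Choose tolerances $d_n\gg d_{n-1}\gg\dots\gg d_{-1}$, depending only on $n$ and $L$, by repeated use of Theorem \ref{th:KS}.

On the handles of $A_0$, take the simplicial interpolant of $h'$, after rounding to $d_{-1}\Z^n$ its values at the vertices within distance $10$ of $\partial A_0$. Since $h'$ is affine there and $d_{-1}$ is small, this is a uniformly bi-Lipschitz embedding.

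We now extend over the other handles, in order of increasing index. We work modulo integer translations of the domain and translations of the target by $d_{-1}\Z^n$. The restrictions of $h'$ to neighbourhoods of handles then lie in a compact family that depends only on $n$ and $L$. Divide this family into finitely many classes of diameter at most $d_{-1}$.

By induction, only finitely many maps $G$ occur on the attaching regions of the $i$-handles. For each class and each such $G$, fix one $d_i/2$-close extension, whenever one exists for some member of the class. It is $d_i$-close to every member. For $n\ge5$ and $i=2$, fix two extensions with nonzero difference. All these lists are finite and depend only on $n$ and $L$.

It remains to deal with the obstruction when $n\ge5$. A regular neighbourhood $U$ of $\Omega$ has $H^3(U,A_0;\Z_2)=0$, since $A_0$ is a disjoint union of cubes and $H^3(\Omega;\Z_2)=0$. Carry out the construction up to index $2$ on a complex containing $U$. On a subcomplex of $U$ that contains a fixed neighbourhood of $\Omega$, the obstruction cocycle is a coboundary relative to $A_0$. By switching between the two listed extensions on suitable $2$-handles we make it zero, and the induction continues.

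The final map has bounded local bi-Lipschitz constants, because the lists are finite. It is injective, because two points with the same image are so close that they lie in the domain of one of the local embeddings. Now undo the rescaling, and let the fine mesh, $\ell$ and $\omega$ tend to zero.
\end{proof}

\section{Estimates in the H\"older and Sobolev norms}\label{se:estimates}

Let $\iota_t$ be the flow of a smooth vector field that points transversally into $\Omega$ along its Lipschitz boundary. For small $t>0$, the map $h\circ\iota_t$ is defined on a neighbourhood of $\Omega$. As $t\to0$, it converges to $h$ in all the senses used below. In the H\"older case this follows by interpolation, and from the identity
\[
(h\circ\iota_t)^{-1}-h^{-1}=(\iota_t^{-1}-\id)\circ h^{-1}.
\]
In the Sobolev case it follows from the continuity of composition with $\iota_t$ in Lebesgue spaces. So we may assume that $h$ satisfies the hypotheses on a bounded open set $U\supset\Omega$. Fix an open set $V$ with $\Omega\subset V$ and $\bar V\subset U$.

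\subsection{Approximation in the H\"older norm}

\begin{proof}[Proof of Theorem \ref{th:holder}]
Fix a small $R>0$. By Sullivan's theorem \cite{Sullivan}, \cite[Theorem 4.4]{TV}, the embedding $h$ is a locally uniform limit of locally bi-Lipschitz embeddings. A single one of these gives $(\delta_0,L_0)$-charts at scale $R$ for all centres near $\bar V$.

For $\e\le\rho\le R$, the H\"older bounds on $h$ and $h^{-1}$ show that $h_\rho$ is $N$-H\"older on $B(0,e^5)$, with exponent $\min\{\alpha,1/2\}$ and
\[
N=C_h\,\e^{-(1/\alpha-1)}\log(1/\e).
\]
Here and below, $C_h$ is independent of $\e$. Apply Proposition \ref{prop:transport} with $\rho_1=\sqrt n\,\e$ and $\rho_2=R$, and then Proposition \ref{prop:glue}. We obtain an embedding $f$ of $V$ with $|h^{-1}f-\id|\le\e$ that is locally $N^\kappa$-bi-Lipschitz. So for any $\lambda>\kappa(1/\alpha-1)$, it is locally $C_h\e^{-\lambda}$-bi-Lipschitz.

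Put $u=f-h$, so that $|u|\le C_h\e^\alpha$. For $x,y$ in a fixed neighbourhood of $\Omega$, at distance $d$, we have
\[
|u(x)-u(y)|\le C_h\min\{\e^\alpha,\ \e^{-\lambda}d+d^\alpha\}\le C_h\bigl(\e^{\alpha(1-\beta)-\lambda\beta}+\e^{\alpha-\beta}\bigr)d^\beta .
\]
For $\beta$ in the stated range, both exponents of $\e$ are positive if $\lambda$ is close enough to $\kappa(1/\alpha-1)$. The same estimate holds for $f^{-1}-h^{-1}$, since this difference is at most $\e$ and $f(V)$ contains a fixed neighbourhood of $h(\Omega)$.

Finally, fix $f$ and apply Proposition \ref{prop:pl} to it. The resulting maps and their inverses converge uniformly and have bounded Lipschitz constants. So they converge in $C^\beta$.
\end{proof}

\subsection{Approximation in the Sobolev norm}

We use Dorronsoro's theorem \cite{Dorronsoro}. For $u\in W^{1,p}(\R^n)$ with $1<p<\infty$, put
\[
b(x,t)=\frac1{t\,|B(x,t)|}\inf_{A\text{ affine}}\int_{B(x,t)}|u-A|,\qquad
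Su(x)=\Bigl(\int_0^\infty b(x,t)^2\,\frac{dt}t\Bigr)^{1/2}.
\]
The theorem says that $Su\in L^p$.

\begin{proof}[Proof of Theorem \ref{th:sobolev}]
We may assume $p>4n$. Then $h$ and $h^{-1}$ are differentiable almost everywhere and preserve null sets. In particular, $Dh$ is invertible almost everywhere. We have $|\det A|\ge|A^{-1}|^{-n}$ for the operator norm, so a change of variables gives
\[
H:=|Dh|+|(Dh)^{-1}|\in L^{p-n}(U).
\]
Let $u$ be a cut-off of $h$ that equals $h$ near $\bar V$. Let $\mathcal M$ be the maximal operator, with functions extended by zero outside $U$. Then
\[
G:=2+\bigl(\mathcal M(H^{3n})\bigr)^{1/(3n)}+Su\in L^{p-n}(U),
\]
and $G\ge H$ almost everywhere. In what follows, the H\"older exponent is $1/2$ and $C$ depends only on $n$.

\medskip\noindent\emph{Charts at good centres.}
Suppose that $x_0$ is near $\bar V$ and $G(x_0)\le N$. We claim that for small $\e$ there is a $(\delta,N^C)$-chart at scale $\sqrt n\,\e$.

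For all small $\rho$, with $B=B(0,e^6)$, we have
\[
\int_B|Dh_\rho|^{2n}+\int_{h_\rho(B)}|D(h_\rho^{-1})|^{2n}\le CN^{3n}.
\]
Morrey's inequality gives the upper H\"older bound for $h_\rho$. For the lower bound, let $x\in B(0,e^5)$, and consider the largest ball about $h_\rho(x)$ contained in $h_\rho(B)$. On this ball, Morrey's inequality gives
\[
|h_\rho^{-1}(y)-x|\le N^C|y-h_\rho(x)|^{1/2}.
\]
Taking $y$ to be a point of contact with $h_\rho(\partial B)$ shows that the radius is at least $N^{-C}$. So the same inequality holds for all $y\in h_\rho(B)$, with a larger $C$. Thus $h_\rho$ is $N^C$-H\"older on $B(0,e^5)$ for all small $\rho$.

Since $Su(x_0)\le N$, for any $C_1$ there is $t\le\e$ with
\[
\log(\e/t)\le N^{2C_1+2},\qquad b(x_0,t)\le N^{-C_1}.
\]
Put $\rho_1=e^{-6}t$. Then $h_{\rho_1}$ is close in mean to an affine map on $B$. By the upper H\"older bound, it is uniformly close to that map on $B(0,e^4)$, with any prescribed polynomially small error if $C_1$ is large. By the lower bound, the affine map is $N^C$-bi-Lipschitz, and after rescaling it is a $(\delta_0,N^C)$-chart at scale $\rho_1$. Proposition \ref{prop:transport} proves the claim.

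\medskip\noindent\emph{The approximating maps.}
Let $N_z$ be a large constant times the average of $G$ over $B(z,6\sqrt n\,\e)$. By Chebyshev's inequality, some $x_0$ satisfying \eqref{eq:centre} has $G(x_0)\le N_z$. So there is a locally $N_z^C$-bi-Lipschitz map $g_z$ as in Proposition \ref{prop:glue}. Let $h^\e$ be the mollification of $h$ at scale $\e$. Whenever $h^\e|_{Q_z}$ itself has these properties, we choose it as $g_z$.

Proposition \ref{prop:glue} gives embeddings $f_\e$ of $V$, converging uniformly to $h$, with
\begin{equation}\label{eq:dominate}
|Df_\e|+|(Df_\e)^{-1}|\le C(\mathcal MG)^{\kappa}\quad\text{almost everywhere},
\end{equation}
where $\kappa$ depends only on $n$.

Let $x$ be a Lebesgue point of $Dh$ and $G$ at which $h$ has an invertible differential. On $B(x,C\e)$ we have $Dh^\e\to Dh(x)$ uniformly and $|h^{-1}h^\e-\id|=o(\e)$. So for small $\e$, all the charts near $x$ are restrictions of $h^\e$. By part (b) of Proposition \ref{prop:glue}, $Df_\e(x)\to Dh(x)$.

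Put $r=2q+n$, and suppose that $\kappa r\le p-n$. This holds if $p\ge C(n)q$. By \eqref{eq:dominate} and dominated convergence,
\begin{equation}\label{eq:converge}
Df_\e\to Dh,\qquad(Df_\e)^{-1}\to(Dh)^{-1}\qquad\text{in }L^r(\Omega).
\end{equation}
Each $f_\e$ is locally bi-Lipschitz with a finite constant. By Proposition \ref{prop:pl} and a diagonal argument, there are piecewise affine embeddings $f_j$ that converge uniformly to $h$ and also satisfy \eqref{eq:converge}. This gives convergence in $W^{1,q}$ and convergence of the energies.

Each compact subset of $h(\Omega^\circ)$ lies in $f_j(\Omega)$ for large $j$, and $f_j^{-1}\to h^{-1}$ uniformly on it. For $\varphi\in C_c(h(\Omega^\circ))$, a change of variables and \eqref{eq:converge} give
\[
\int\varphi\,|D(f_j^{-1})|^{2q}=\int_\Omega\varphi(f_j)\,|(Df_j)^{-1}|^{2q}\,|\det Df_j|\ \longrightarrow\ \int\varphi\,|D(h^{-1})|^{2q},
\]
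where we now use the Frobenius norm. So the inverses converge weakly in $W^{1,2q}_{\rm loc}$, with convergence of the norms. By uniform convexity they converge strongly.
\end{proof}

We end with some comments on optimality. The range of $\beta$ in Theorem \ref{th:holder} tends to the full range $\beta<1$ as $\alpha\to1$. We have not computed $\kappa$ or $C(n)$. Our argument does not decide whether every $\beta<\alpha$ can be reached, whether $q=p$ is possible for large $p$, or whether the hypotheses on $h^{-1}$ can be dropped. The condition $H^3(\Omega;\Z_2)=0$ enters only in Proposition \ref{prop:pl}, which justifies the bi-Lipschitz versions stated in the Introduction. In dimension four, Proposition \ref{prop:skeleton} would be needed for $k=2=n-2$, and there the count of crossings fails. Since uniform approximation itself is false in that dimension \cite{DS}, a different idea would be required.

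\begin{small}

\end{small}
\end{document}
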